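\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\e{\varepsilon}
\def\cH{{\mathcal H}}
\def\cE{{\mathcal E}}
\def\cR{{\mathcal R}}
\def\cX{{\mathcal X}}
\def\cG{{\mathcal G}}
\def\m{{\mathfrak m}}
\def\bQ{{\mathbf Q}}
\def\one{{\mathbf 1}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[The cubic Szeg\H o equation on the whole Hardy space]
{Action-angle variables and invariant tori for the cubic Szeg\H o equation on the whole Hardy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B15, 37K15, 47B35}
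\maketitle

\begin{quote}\small
\textsc{R\'esum\'e.} Nous associons des actions et des angles \`a toute fonction de l'espace de Hardy du cercle, sans hypoth\`ese sur son op\'erateur de Hankel. Cette transformation s'inverse explicitement et lin\'earise l'\'equation de Szeg\H o cubique. Son image est d\'ecrite par une identit\'e de Plancherel, dont la validit\'e est une propri\'et\'e locale en la variable spectrale. Nous en d\'eduisons une caract\'erisation des solutions presque p\'eriodiques.

\medskip
\textsc{Abstract.} We attach actions and angles to every function of the Hardy space of the circle. The Hankel operator may be unbounded, and of any spectral type and multiplicity. The action is a spectral shift function, and the angle is a family of symmetric Schur functions of size at most two. This transformation has an explicit inverse and linearizes the cubic Szeg\H o equation. Its range is described by one Plancherel identity, whose validity is shown to be local in the spectral variable. We then characterize the almost periodic solutions, and prove that every ergodic invariant measure comes from a translation on a compact group. Two examples show that pure point spectrum is neither sufficient nor necessary for almost periodicity.
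\end{quote}

\section{Introduction}

\subsection{The cubic Szeg\H o equation}
Let $L^2_+$ be the Hardy space of the unit disc $\D$, viewed as a subspace of $L^2(\T)$ with normalized measure. Its inner product $(\cdot|\cdot)$ is linear in the first variable. Denote by $\Pi$ the orthogonal projector onto $L^2_+$, and by $S$ the multiplication by $z$. G\'erard and Grellier \cite{GG1} introduced the equation
\begin{equation}\label{szego}
i\partial_tu=\Pi(|u|^2u)
\end{equation}
and found that it is integrable. Its Lax operators are the antilinear Hankel operators
$$H_u(h)=\Pi(u\overline h),\qquad K_u=H_{S^*u}.$$
The main result of \cite{GG2} provides action-angle variables for generic $u$ in the Sobolev space $H^{1/2}_+$. If $H_ue_j=\lambda_je_j$ and $K_uf_j=\mu_jf_j$, with $\lambda_1>\mu_1>\lambda_2>\cdots$, the actions are $2\lambda_j^2$ and $2\mu_j^2$, and the angles are $\varphi_j=\arg(1|e_j)^2$ and $\theta_j=\arg(u|f_j)^2$. The construction was extended in \cite{GG4} to all compact Hankel operators, the angles being replaced by finite Blaschke products.

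The phase space of \eqref{szego} is now known to be much larger. Let us call an antilinear operator self-adjoint if it is so for the real inner product ${\rm Re}(\cdot|\cdot)$. Such an operator has a functional calculus for real Borel functions. We shall use the following results of G\'erard and Pushnitski \cite{GP3}. For every $u\in L^2_+$, the operator $H_u$ is self-adjoint on its maximal domain, and polynomials form a core. The operator $K_u$ has the same domain, on which $K_u=S^*H_u=H_uS$, and
\begin{equation}\label{rankone}
K_u^2=H_u^2-(\,\cdot\,|u)u .
\end{equation}
The flow of \eqref{szego} extends continuously to $L^2_+$, preserves the norm, and is still given by the formula of \cite{GG3},
\begin{equation}\label{explicit}
u(t,z)=\big((I-z\,e^{-itH_{u_0}^2}e^{itK_{u_0}^2}S^*)^{-1}e^{-itH_{u_0}^2}u_0\,\big|\,1\big).
\end{equation}
It has no continuous extension to Sobolev spaces of negative order. By a solution we mean a trajectory of this flow. Our aim is to construct actions and angles on all of $L^2_+$, and to use them to find the invariant tori.

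\subsection{Action-angle variables on the Hardy space}
We call \emph{action} any function $\xi\in L^1(0,\infty)$ with $0\le\xi\le1$. An action determines finite positive measures $\rho,\tilde\rho$ on $(0,\infty)$ and a number $c_0\ge0$ through
\begin{equation}\label{Delta}
\begin{gathered}
\Delta(\omega):=\exp\int_0^\infty\frac{\xi(\sigma)\,d\sigma}{\sigma-\omega}
=1-\frac{c_0}\omega+\int\frac{d\tilde\rho(\sigma)}{\sigma-\omega},\\
\frac1{\Delta(\omega)}=1-\int\frac{d\rho(\sigma)}{\sigma-\omega}.
\end{gathered}
\end{equation}
The singular parts of $\rho$ and $\tilde\rho$ are mutually singular, and both absolutely continuous parts are equivalent to Lebesgue measure on $\{0<\xi<1\}$. These facts belong to the Aronszajn--Donoghue theory, see \cite[Chapters 11--12]{Si}. We set
$$\m=\rho+\tilde\rho,\qquad \cE=L^2(\rho)\oplus L^2(\tilde\rho).$$

An \emph{angle} over $\xi$ is a measurable family, defined for $\m$-almost every $\sigma$, of holomorphic functions on $\D$ of the form
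\begin{equation}\label{angle}
\Theta_\sigma(\zeta)=\begin{pmatrix}\alpha_\sigma(\zeta^2)&\zeta\beta_\sigma(\zeta^2)\\ \zeta\beta_\sigma(\zeta^2)&\delta_\sigma(\zeta^2)\end{pmatrix},\qquad \|\Theta_\sigma(\zeta)\|\le1 .
\end{equation}
It is understood that only the entry $\alpha_\sigma$ is present on the singular part of $\rho$, and only the entry $\delta_\sigma$ on the singular part of $\tilde\rho$. Multiplication of the two components by $(d\rho/d\m)^{1/2}$ and $(d\tilde\rho/d\m)^{1/2}$ embeds $\cE$ in $L^2(\m;\C^2)$, and so \eqref{angle} defines a contraction $\Theta(\zeta)$ on $\cE$. Equivalently, an angle is a holomorphic family of contractions on $\cE$ which commute with multiplication by functions of $\sigma$ and satisfy
\begin{equation}\label{symmetries}
\Theta(\zeta)^*=\kappa\,\Theta(\zeta)\,\kappa,\qquad \Theta(-\zeta)=\epsilon\,\Theta(\zeta)\,\epsilon ,
\end{equation}
where $\kappa$ is complex conjugation and $\epsilon={\rm diag}(1,-1)$. A pair $D=(\xi,\Theta)$ is called a \emph{datum}.

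Let us define the datum $\chi(u)$ of a function $u\in L^2_+$. The action is given by
\begin{equation}\label{action}
\Delta(\omega)=1+((K_u^2-\omega)^{-1}u|u).
\end{equation}
Then $\rho$ and $\tilde\rho$ are the spectral measures of $u$ on $(0,\infty)$ for $H_u^2$ and $K_u^2$. Hence $\iota f=f(H_u^2)u$ and $\tilde\iota g=g(K_u^2)u$, with the convention $g(0)=0$, are isometries on $L^2(\rho)$ and $L^2(\tilde\rho)$. Let $\cR_u$ be the closure of the range of $H_u$, and put
$$\cH_1=\cR_u\ominus\Ran\iota,\qquad J=\sgn H_u,\qquad \tilde J=\sgn K_u.$$
For $\zeta\in\D$ and $x=(x_1,x_2)\in\cE$, the system
\begin{equation}\label{system}
J(\iota x_1+\zeta h)=\iota\overline{y_1}+k,\qquad
\tilde J(\tilde\iota\,\overline{x_2}+\overline\zeta k)=\tilde\iota y_2+h
\end{equation}
has a unique solution $y\in\cE$, $h,k\in\cH_1$. The angle of $u$ is defined by $\Theta(\zeta)x=y$.

In the other direction, every action defines two contractions $C$ and $Q$ from $L^2(\rho)$ to $L^2(\tilde\rho)$ by the formulae
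\begin{equation}\label{CQ}
C\frac1{\sigma-\omega}=\frac1{\Delta(\omega)}\frac1{\sigma-\omega},\qquad
Q\frac{\sqrt\sigma}{\sigma-\omega}=\frac1{\Delta(\omega)}\frac{\sqrt\sigma}{\sigma-\omega},
\end{equation}
for $\omega\notin\R$. With $\bQ=\left(\begin{smallmatrix}0&C^*\\Q&0\end{smallmatrix}\right)$, we associate to a datum $D$ the holomorphic function $U(D)$ given by
\begin{equation}\label{inverse}
U(D)(\zeta^2)=\Big(\Theta(\zeta)\big(I-\zeta\bQ\Theta(\zeta)\big)^{-1}\binom10\,\Big|\,\binom{\sigma^{-1/2}}0\Big)_{\cE}.
\end{equation}
We can now state the main theorem.

\begin{theorem}\label{main}
For every datum $D=(\xi,\Theta)$, the function $U(D)$ belongs to $L^2_+$ and
\begin{equation}\label{bessel}
\|U(D)\|^2\le\int_0^\infty\xi(\sigma)\,d\sigma .
\end{equation}
The mapping $\chi$ is a bijection from $L^2_+$ onto the set $\Xi$ of data for which \eqref{bessel} is an equality, and its inverse is $U$. Along every solution of \eqref{szego}, the action $\xi$ is constant and
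\begin{equation}\label{linear}
\alpha_\sigma(t)=e^{-it\sigma}\alpha_\sigma(0),\qquad \beta_\sigma(t)=\beta_\sigma(0),\qquad \delta_\sigma(t)=e^{it\sigma}\delta_\sigma(0).
\end{equation}
\end{theorem}

In the generic case of \cite{GG2}, $\xi$ is the indicator function of $\bigcup_j(\mu_j^2,\lambda_j^2)$, and the angle reduces to the constants $\alpha_{\lambda_j^2}=e^{-i\varphi_j}$ and $\delta_{\mu_j^2}=e^{-i\theta_j}$.

Several classes of bounded non compact operators have been treated before. G\'erard and Pushnitski solved the inverse problem when both Hankel matrices are nonnegative, with $\xi$ as the spectral datum \cite{GP1}, and when $H_u^2$ has finite spectrum \cite{GP2}. The closest work is that of G\'erard, Pushnitski and Treil \cite{GPT}. For bounded operators with simple spectrum, they prove that the spectral map is one to one and is not onto. Liang and Treil \cite{LT} allow every bounded Hankel operator, but their datum is a tuple of operators up to equivalence. Finding concrete data when absolutely continuous spectrum and multiplicity occur together is singled out as a fundamental open question at the end of \cite[Section 1]{GPT}. The matrices \eqref{angle} answer it, for unbounded operators as well. Like \cite{GPT} and \cite{LT}, we use the idea of Megretskii, Peller and Treil \cite{MPT} of reducing the inverse problem to the asymptotic stability of a contraction.

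\subsection{Application to inverse problems for Hankel operators}
The identity which defines $\Xi$ involves the whole spectrum, but its validity is a local matter. We say that two data \emph{agree} on an open interval if their actions and their angles coincide there. The condition on the angles makes sense, because equality of the actions forces the corresponding measures to be equivalent on the interval.

\begin{theorem}\label{local}
A datum belongs to $\Xi$ if and only if every point of $(0,\infty)$ has a neighbourhood on which it agrees with some element of $\Xi$.
\end{theorem}

In particular, no condition arises at $0$ or at infinity. This solves the inverse problem completely for discrete actions. Denote by $\mathcal I$ the set of inner functions, with the topology of pointwise convergence in $\D$.

\begin{corollary}\label{discrete}
Let $\xi$ be a piecewise constant action with values in $\{0,1\}$, whose set of jumps $\Sigma\subset(0,\infty)$ has no accumulation point in $(0,\infty)$. Then the angles define a homeomorphism from the set of $u\in L^2_+$ with action $\xi$ onto $\mathcal I^\Sigma$. All the corresponding solutions are almost periodic with values in $L^2_+$.
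\end{corollary}

The surjectivity statements of \cite{GG2,GG4,GP2} correspond to bounded sets $\Sigma$, with finite Blaschke products if $\Sigma$ is infinite. Corollary \ref{discrete} also gives invariant tori made of unbounded Hankel operators. For instance, there is one for every sequence $0<\mu_1<\lambda_1<\mu_2<\cdots$ tending to infinity with $\sum_j(\lambda_j^2-\mu_j^2)<\infty$.

\subsection{Invariant tori and almost periodic solutions}
We call a datum \emph{reflectionless} if $\alpha_\sigma$ vanishes on the continuous part of $\rho$ and $\delta_\sigma$ vanishes on the continuous part of $\tilde\rho$. Let $\Sigma$ be the set of atoms of $\m$. The torus $\T^\Sigma$ acts on the data over $\xi$, by multiplying the scalar function attached to each atom. Let $\gamma_t\in\T^\Sigma$ have the components $e^{-it\sigma}$ at the atoms of $\rho$ and $e^{it\sigma}$ at the atoms of $\tilde\rho$. The closure $\Gamma$ of $\{\gamma_t:t\in\R\}$ is a compact group.

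\begin{theorem}\label{tori}
Let $u_0\in L^2_+$ and $D=\chi(u_0)$. The following properties of the solution $u(t)$ are equivalent.
\begin{enumerate}
\item[(a)] Every Fourier coefficient of $u(t)$ is almost periodic.
\item[(b)] For every $\e>0$, the set of $t>0$ such that $\|u(t)-u_0\|<\e$ has positive upper density.
\item[(c)] The datum $D$ is reflectionless.
\end{enumerate}
They imply that $\m$ has no singular continuous part. The solution is almost periodic with values in $L^2_+$ if and only if $D$ is reflectionless and $\Gamma D\subset\Xi$.
\end{theorem}

\begin{corollary}\label{measures}
Every ergodic invariant Borel probability measure of \eqref{szego} on $L^2_+$ is the image of the Haar measure of $\Gamma$ by $\gamma\mapsto U(\gamma D)$, for some reflectionless $D\in\Xi$.
\end{corollary}

Almost periodicity for data in $H^{1/2}_+$ is proved in \cite{GG4}, and solutions with bounded $H_u$ which are not almost periodic were found in \cite{GPT}. One might guess that almost periodicity amounts to pure point spectrum. Both implications are false.

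\begin{theorem}\label{examples}
{\rm (i)} Let $q\in(0,1)$ be transcendental. There exists $u_0$ such that $H_{u_0}^2$ and $K_{u_0}^2$ have simple pure point spectrum on $\cR_{u_0}$, with eigenvalues $1+q^{2j+1}$ and $1+q^{2j+2}$, $j\ge0$, and whose trajectory is not relatively compact in $L^2_+$.

{\rm (ii)} There exists $u_0$ such that $H_{u_0}$ is bounded, the absolutely continuous spectrum of $H_{u_0}^2$ is $[2,3]$, and the solution is almost periodic with values in $L^2_+$.
\end{theorem}

Let us point out the limits of these results. The set $\Xi$ is described by an analytic condition, and this cannot be replaced by a separate condition at each spectral point. Indeed, in the proof of (i), one sequence of unimodular angles belongs to $\Xi$, and so do its finite modifications by Theorem \ref{local}, while another sequence does not. We prove that the angles of $u\in L^2_+$ are inner at the atoms, but we do not know whether they are inner on the continuous spectrum. Finally, we do not attempt to extend the symplectic identity of \cite{GG2} to this setting, nor the continuity with respect to the actions.

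\subsection{Organization of the paper}
Section \ref{preli} studies abstract pairs of operators satisfying \eqref{rankone}. Theorem \ref{main} is proved in Section \ref{aa}, and Theorem \ref{local} with its corollary in Section \ref{inv}. Section \ref{sectori} contains the proofs of Theorem \ref{tori} and Corollary \ref{measures}. The two examples are constructed in Section \ref{secex}.

\section{Preliminaries}\label{preli}

\subsection{Triples and their actions}
A \emph{triple} $(H,K,u)$ consists of a vector $u$ in a separable Hilbert space $\cH$ and of two self-adjoint antilinear operators, such that $H$ is injective and
$$B=A-(\,\cdot\,|u)u,\qquad A:=H^2,\quad B:=K^2.$$
Then $\Dom K=\Dom H$. The \emph{Hankel triple} of $u\in L^2_+$ is obtained by restricting $H_u$ and $K_u$ to $\cR_u$. This space reduces both operators, because $\ker H_u\subset\ker K_u$.

For any triple, $\Delta(\omega)=1+((B-\omega)^{-1}u|u)$ is a Herglotz function which is positive on $(-\infty,0)$. Its exponential representation \cite{Si} gives an action $\xi$ with $\int\xi=\|u\|^2$. The resolvent identity gives
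\begin{equation}\label{resolvent}
(A-\omega)^{-1}u=\Delta(\omega)^{-1}(B-\omega)^{-1}u.
\end{equation}
Hence $\rho$ and $\tilde\rho$ are the spectral measures of $u$ on $(0,\infty)$ for $A$ and $B$. Conversely, for any action, letting $\omega\to0^-$ in \eqref{Delta} gives $\int\sigma^{-1}d\rho\le1$. So $\sigma-(\,\cdot\,|1)1$ is nonnegative on $L^2(\rho)$, and $\xi$ comes from such a pair $A,B$.

We define $\iota,\tilde\iota,J,\tilde J$ as in the introduction. We put $\cH_0=\Ran\iota$ and $\cH_1=\cH_0^\perp$, and denote by $P_1$ the projector onto $\cH_1$. The space $\cH_0$ is the cyclic subspace of $u$ for both $A$ and $B$, and $A=B$ on $\cH_1$. The operator $J$ is a conjugation of $\cH$, and $\tilde J$ is a conjugation of $(\ker K)^\perp=\Ran\tilde\iota\oplus\cH_1$.

Since $B\le A$, there is a contraction $\hat Q$ with $\hat QA^{1/2}=B^{1/2}$. By \eqref{resolvent}, the operators in \eqref{CQ} are given by
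\begin{equation}\label{hatQ}
C=\tilde\iota^*\iota,\qquad \hat Q=\tilde\iota Q\iota^*+P_1 .
\end{equation}
They are therefore contractions, and \eqref{CQ} shows that they commute with complex conjugation.

We need another expression of $C$. For $f\in C_c^\infty(\R)$, choose a compactly supported almost analytic extension $\tilde f$, and put $d\pi_f=\pi^{-1}\bar\partial\tilde f\,d^2\omega$. Then $f(\sigma)=\int(\sigma-\omega)^{-1}d\pi_f(\omega)$, and every power of $|{\rm Im}\,\omega|^{-1}$ is integrable for $|\pi_f|$. By \eqref{CQ} and \eqref{Delta}, $Cf$ is represented by the smooth function
\begin{equation}\label{Cformula}
Cf(\tau)=\int\frac{d\pi_f(\omega)}{\Delta(\omega)(\tau-\omega)}
=f(\tau)+\int\frac{f(\sigma)-f(\tau)}{\sigma-\tau}\,d\rho(\sigma).
\end{equation}
Moreover $Qf=\tau^{1/2}C(\sigma^{-1/2}f)$ for $f\in C_c^\infty(0,\infty)$.

\subsection{The contraction associated to a triple}
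We set
$$T=\tilde J\hat QJ,\qquad p=J\iota(\sigma^{-1/2}).$$
Then $T$ is a linear contraction, $K=TH$, $Hp=u$ and $\|p\|\le1$. Since $|(f|u)|=|(Hf|p)|$ and $H$ has dense range, we have
$$\|Tg\|^2=\|g\|^2-|(g|p)|^2,\qquad g\in\cH.$$
Consequently $Vf=\sum_{n\ge0}(T^nf|p)z^n$ defines a contraction $V:\cH\to L^2_+$, with
\begin{equation}\label{V}
\|Vf\|^2=\|f\|^2-\lim_{n\to\infty}\|T^nf\|^2,\qquad VT=S^*V.
\end{equation}
We call $v=Vu$ the \emph{symbol} of the triple. For a Hankel triple, $T$ is the restriction of $S^*$ and $p$ is the projection of $1$ onto $\cR_u$, so $V$ is the inclusion and $v=u$.

Taking adjoints in $K=TH$ gives $K=HT^*$. Thus $T^*$ preserves $\Dom H$, and $T^nu=HT^{*n}p$. For $f\in\Dom H$, it follows that $(T^nu|f)=(T^nHf|p)$, whence
\begin{equation}\label{smooth}
\sum_{n\ge0}|(T^nu|f)|^2=\|VHf\|^2\le\|Hf\|^2 .
\end{equation}

\begin{lemma}\label{embedding}
Assume $\|v\|=\|u\|$, and let $\mathcal M$ be the closed span of the vectors $T^nu$. Then $T^n\to0$ strongly on $\mathcal M$, and $V^*$ is an isometry from $\cR_v$ onto $\mathcal M$. It sends $v$ to $u$, and it intertwines the Borel functions of $H_v,K_v$ with those of $H,K$.
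\end{lemma}

\begin{proof}
By \eqref{V}, $T^nu\to0$. Hence $T^n\to0$ on $\mathcal M$, and $V$ is isometric there. As $V$ is a contraction, $V^*V=I$ on $\mathcal M$. Since $VT^nu=S^{*n}v=H_vz^n$ and polynomials are a core, $V\mathcal M=\cR_v$. Next,
$$HV^*z^n=HT^{*n}p=T^nu=V^*H_vz^n .$$
Using the core again, we get $HV^*=V^*H_v$ on $\Dom H_v$. On the same domain,
$$KV^*=HT^*V^*=HV^*S=V^*K_v.$$
Finally, a bounded operator which intertwines two self-adjoint operators intertwines their Borel functions.
\end{proof}

\subsection{Two lemmas on the loss of mass}
We now study the difference $\|u\|^2-\|v\|^2$ for an arbitrary triple. The first lemma distributes it on the circle. Put $\Phi(z)=(I-zT)^{-1}u$.

\begin{lemma}\label{density}
As $r\to1$, the functions $z\mapsto(1-r^2)\|\Phi(rz)\|^2$ converge, almost everywhere on $\T$ and in $L^1(\T)$, to a function $d\ge0$. The Poisson integral of $|v|^2+d$ is $2{\rm Re}(\Phi|u)-\|u\|^2$. In particular,
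$$\int_\T d=\|u\|^2-\|v\|^2.$$
\end{lemma}

\begin{proof}
The sesquilinear form
$$((I-zT)^{-1}f|g)+(f|(I-zT)^{-1}g)-(f|g)$$
is nonnegative and harmonic in $z\in\D$. It is therefore the Poisson integral of a measure $\nu_{f,g}$, of total variation at most $\|f\|\|g\|$. If $g\in\Dom H$, the Fourier coefficients of $\nu_{u,g}$ of positive index are square summable by \eqref{smooth}. By the theorem of F. and M. Riesz, $\nu_{u,g}$ is absolutely continuous. Letting $g\to u$, we see that so is $\nu_{u,u}$. It remains to let $|z|\to1$ in
\begin{align*}
2{\rm Re}(\Phi|u)-\|u\|^2&=\|\Phi\|^2-|z|^2\|T\Phi\|^2\\
&=(1-|z|^2)\|\Phi(z)\|^2+|z|^2|v(z)|^2.\qedhere
\end{align*}
\end{proof}

The second lemma shows that no mass is lost through the two ends of the spectrum.

\begin{lemma}\label{ends}
If $\liminf_n\|\one_{[a,b]}(A)T^nu\|=0$ whenever $0<a<b<\infty$, then $\|v\|=\|u\|$.
\end{lemma}

\begin{proof}
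Let $L=\lim\|T^nu\|^2=\|u\|^2-\|v\|^2$. From $T^nu=HT^{*n}p$ we get
$$\|\one_{[0,a]}(A)T^nu\|^2\le a.$$
For $s>0$, set $R=(I+sA)^{-1}$, $\tilde R=(I+sB)^{-1}$ and $c=(1-s(Ru|u))^{-1}$. Then
$$\tilde R=R+cs(\,\cdot\,|Ru)Ru,\qquad B\tilde R=AR-c(\,\cdot\,|Ru)Ru .$$
The second identity gives $(\tilde RTg|Tg)=(Rg|g)-c|(g|Rp)|^2$ for $g\in\Ran H$, hence for all $g$. With the first one, we obtain
$$(RTg|Tg)=(Rg|g)-c|(g|Rp)|^2-cs|(Tg|Ru)|^2 .$$
Sum this over $g=u,\dots,T^{n-1}u$, and use \eqref{smooth} with $HRp=Ru$. We find
$$(RT^nu|T^nu)\ge(Ru|u)-c\|VRu\|^2-cs\|HRu\|^2=:L_s .$$
As $s\to0$, we have $c\to1$, $Ru\to u$, and
$$s\|HRu\|^2=\int\frac{s\sigma}{(1+s\sigma)^2}\,d\rho\to0.$$
Thus $L_s\to L$. Since $\one_{(1/s,\infty)}(A)\le2(I-R)$, the assumption with $b=1/s$ yields $L\le a+2(L-L_s)$. Letting $a$ and $s$ tend to $0$, we get $L=0$.
\end{proof}

\section{The action-angle variables}\label{aa}

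The proof of Theorem \ref{main} has four steps. We attach an angle to every triple, and we show that \eqref{inverse} computes the symbol. We then prove that every datum comes from a triple. Finally, Lemma \ref{embedding} identifies the range of $\chi$ and gives the evolution.

\subsection{The angle of a triple}
Consider the system \eqref{system} for an arbitrary triple, and write
$$F=\iota x_1+\zeta h,\qquad G=\tilde\iota\,\overline{x_2}+\overline\zeta k,\qquad N=P_1\tilde JP_1J .$$
The components of \eqref{system} in $\cH_1$ are equivalent to $k=P_1JF$ and
$$(I-\zeta^2N)h=P_1\tilde J\tilde\iota\,\overline{x_2}+\zeta N\iota x_1 .$$
The other components determine $y$. Since $N$ is a linear contraction, there is a unique solution, and $y=\Theta(\zeta)x$ is linear in $x$ and holomorphic in $\zeta$.

Let us check that $\Theta$ is an angle. Put $s=\|h\|^2+\|k\|^2$. As $J$ and $\tilde J$ are isometric,
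$$\|F\|^2+\|G\|^2=\|x\|^2+|\zeta|^2s=\|y\|^2+s .$$
Hence $\Theta(\zeta)$ is a contraction, and
\begin{equation}\label{energy}
[x]_\zeta^2:=\|x\|^2-|\zeta|^2\|\Theta(\zeta)x\|^2=(1-|\zeta|^2)(\|F\|^2+\|G\|^2).
\end{equation}
If $\phi$ is a bounded real Borel function, then $\phi(A)=\phi(B)$ on $\cH_1$, so $(\phi x,\phi y,\phi(A)h,\phi(A)k)$ is again a solution. Thus $\Theta(\zeta)$ commutes with $\phi$, and
\begin{equation}\label{localenergy}
(1-|\zeta|^2)\|\phi(A)F\|^2\le[\phi x]^2_\zeta .
\end{equation}
Given two solutions with the same $\zeta$, the expression
$$(F'|JF)+(\tilde JG|G')=\int x_1'y_1\,d\rho+\int x_2'y_2\,d\tilde\rho+\zeta(h'|k)+\zeta(h|k')$$
is unchanged when they are exchanged. This proves the first identity in \eqref{symmetries}. The second one follows by changing the signs of $\zeta,x_2,y_2,h$.

\subsection{The inverse spectral formula}
For $g\in\cE$, we set
$$x^g(\zeta)=(I-\zeta\bQ\Theta(\zeta))^{-1}g.$$

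\begin{proposition}\label{formula}
Consider a triple with datum $D$. The solution of \eqref{system} with $x=x^g(\zeta)$ satisfies
\begin{equation}\label{FG}
F=(I-\zeta^2T)^{-1}(\iota g_1+\zeta\tilde J\tilde\iota\,\overline{g_2}),\qquad
\tilde JG=\tilde J\tilde\iota\,\overline{g_2}+\zeta TF .
\end{equation}
The symbol of the triple is $U(D)$.
\end{proposition}

\begin{proof}
We have $x_1=g_1+\zeta C^*y_2$ and $x_2=g_2+\zeta Qy_1$. By \eqref{hatQ}, $\iota C^*=\tilde\iota$, and
\begin{align*}
F&=\iota g_1+\zeta(\tilde\iota y_2+h)=\iota g_1+\zeta\tilde JG,\\
G&=\tilde\iota\,\overline{g_2}+\overline\zeta(\tilde\iota Q\overline{y_1}+k)=\tilde\iota\,\overline{g_2}+\overline\zeta\hat QJF .
\end{align*}
This gives \eqref{FG}. For $g=(1,0)$ we get $F=\Phi(\zeta^2)$, and therefore
\[v(\zeta^2)=(F|p)=(\iota(\sigma^{-1/2})|JF)=\int y_1\,\sigma^{-1/2}\,d\rho=U(D)(\zeta^2).\qedhere\]
\end{proof}

\subsection{Every datum comes from a triple}
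We use the realization theorem for operator valued Schur functions, see \cite{Br}. Let $\Theta$ be holomorphic on $\D$, with values in the contractions of $\cE$. Then there exist a Hilbert space $\cX$ and a unitary operator $W$ on $\cE\oplus\cX$ with the following two properties. The spaces $W^n\cE$, $n\in\Z$, span a dense subspace, and
\begin{equation}\label{colligation}
y=\Theta(\zeta)x\iff W(x+\zeta e)=y+e\ \text{ for some }e\in\cX .
\end{equation}
The pair $(\cX,W)$ is unique, up to a unique unitary operator which is the identity on $\cE$.

\begin{proposition}\label{realization}
Every datum is the datum of a triple for which the spectral measure of $A$ is absolutely continuous with respect to $\m$.
\end{proposition}

\begin{proof}
By uniqueness, the symmetries of $\Theta$ extend to $\cE\oplus\cX$. First, multiplication by $e^{it\sigma}$ extends to a unitary group commuting with $W$. This group sends $W^nx$ to $W^ne^{it\sigma}x$ for $x\in\cE$, so it is strongly continuous. Its generator $\mathbf A$ satisfies $\phi(\mathbf A)W^nx=W^n\phi x$ for bounded Borel $\phi$. In particular, the spectral measure of $\mathbf A$ is absolutely continuous with respect to $\m$.

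Second, $W^*$ realizes the function $\Theta(\overline\zeta)^*=\kappa\Theta(\overline\zeta)\kappa$. Hence $\kappa$ extends to an antiunitary operator such that $\kappa W^nx=W^{-n}\overline x$. This is a conjugation which commutes with the real functions of $\mathbf A$, and $\kappa W\kappa=W^*$.

Third, $(I\oplus-I)W$ realizes $\Theta(-\zeta)=\epsilon\Theta(\zeta)\epsilon$. Hence there is a unique unitary operator $\eta$ on $\cX$ such that
\begin{equation}\label{parity}
W(\epsilon\oplus\eta)=(\epsilon\oplus-\eta)W .
\end{equation}
Then $I\oplus\eta^2$ commutes with $W$, so $\eta^2=I$. The operators $e^{it\mathbf A}\eta e^{-it\mathbf A}$ and $-\kappa\eta\kappa$ also satisfy \eqref{parity}, so they equal $\eta$. Therefore the spaces $\cX_\pm=\ker(\eta\mp I)$ reduce $\mathbf A$ and are exchanged by $\kappa$. By \eqref{parity}, $W$ maps $L^2(\rho)\oplus\cX_+$ onto $L^2(\rho)\oplus\cX_-$, and $L^2(\tilde\rho)\oplus\cX_-$ onto $L^2(\tilde\rho)\oplus\cX_+$. Thus
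$$J=\kappa W\ \text{ on }L^2(\rho)\oplus\cX_+,\qquad \tilde J=W\kappa\ \text{ on }L^2(\tilde\rho)\oplus\cX_+$$
are conjugations which commute with the real functions of $\mathbf A$.

Take $\cH=L^2(\rho)\oplus\cX_+$ and $u=1\oplus0$. Let $A$ be the restriction of $\mathbf A$, and $B=A-(\,\cdot\,|u)u$. The map $\tilde\iota\oplus I$ identifies $L^2(\tilde\rho)\oplus\cX_+$ with $(\ker B)^\perp$, and $\mathbf A$ with $B$. So $H=JA^{1/2}$ and $K=\tilde JB^{1/2}$ define a triple with action $\xi$ and with $\cH_1=\cX_+$. If we write $e=h+\kappa k$ with $h,k\in\cX_+$, the equation in \eqref{colligation} splits into
$$W(x_1+\zeta h)=y_1+\kappa k,\qquad W(x_2+\zeta\kappa k)=y_2+h .$$
This is \eqref{system}, so the angle of the triple is $\Theta$.
\end{proof}

\subsection{The range of $\chi$ and the evolution}\label{evolution}
We now prove Theorem \ref{main}. Inequality \eqref{bessel} follows from Propositions \ref{formula} and \ref{realization} and from \eqref{V}. Proposition \ref{formula}, applied to the Hankel triple, gives $U(\chi(u))=u$. Hence $\chi$ is one to one and takes its values in $\Xi$.

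Conversely, let $D\in\Xi$. Realize it by a triple, and set $v=U(D)$. The isometry of Lemma \ref{embedding} shows that the Hankel triple of $v$ has the same action. It also sends the solutions of \eqref{system} for that triple to solutions for the given one. Hence $\chi(v)=D$. We note that the spectral measure of $H_v^2$ on $\cR_v$ is absolutely continuous with respect to $\m$, by Proposition \ref{realization}.

Next, let $(H,K,u_0)$ be the Hankel triple of $u_0$, and put
$$H_t=e^{itA}H=e^{itA/2}He^{-itA/2},\qquad K_t=e^{itB}K .$$
Then $(H_t,K_t,u_0)$ is a triple with the same $A$ and $B$, and
$$J_t=e^{itA}J,\quad \tilde J_t=e^{itB}\tilde J,\quad T_t=e^{itB}S^*e^{-itA},\quad p_t=e^{itA}p .$$
Apply $e^{itA/2}$ to the first equation of \eqref{system} and $e^{itB/2}$ to the second. We find that the angle of the new triple is $E_t\Theta E_t$, where $E_t={\rm diag}(e^{-it\sigma/2},e^{it\sigma/2})$. Its symbol is
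$$\sum_{n\ge0}z^n\big((e^{-itA}e^{itB}S^*)^ne^{-itA}u_0\,\big|\,p\big),$$
which is $u(t)$ by \eqref{explicit}. Since $\|u(t)\|=\|u_0\|$, the datum $(\xi,E_t\Theta E_t)$ belongs to $\Xi$, and so it equals $\chi(u(t))$. This is \eqref{linear}, and Theorem \ref{main} is proved.

\smallskip
We record two by-products. For the triple $(H_t,K_t,u_0)$, the space $\mathcal M$ of Lemma \ref{embedding} is invariant under $T_t$ and under the bounded functions of $A$ and $B$. Hence it is invariant under $S^*$, and it equals $\cR_{u_0}$. We obtain a unitary operator $V_t:\cR_{u_0}\to\cR_{u(t)}$ such that
\begin{equation}\label{Vt}
V_tu_0=u(t),\qquad H_{u(t)}V_t=V_tH_t,\qquad K_{u(t)}V_t=V_tK_t .
\end{equation}
Also, expanding \eqref{inverse} in a Neumann series and using \eqref{bessel}, we see that
\begin{equation}\label{continuity}
\Theta_n(\zeta)\to\Theta(\zeta)\text{ strongly for all }\zeta\ \Longrightarrow\ U(\xi,\Theta_n)\rightharpoonup U(\xi,\Theta).
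\end{equation}

\section{Inverse spectral problems for Hankel operators}\label{inv}

\subsection{A necessary condition}
Recall the norm $[\,\cdot\,]_\zeta$ from \eqref{energy}. For $g\in\cE$ and $0<r<1$, let $\e_r(g)^2$ be the mean value of $[x^g(\zeta)]_\zeta^2$ on the circle $|\zeta|=r$.

\begin{proposition}\label{necessary}
Let $D\in\Xi$. Then $\e_r(g)\le M\|g\|$ with an absolute constant $M$, and $\e_r(g)\to0$ as $r\to1$. The angle is an inner function at every atom of $\m$. It does not vanish identically on any set of positive measure for $\m$.
\end{proposition}

\begin{proof}
We use the Hankel triple, for which $T^n\to0$ strongly. The mean value of $(1-r^2)\|(I-\zeta^2T)^{-1}f\|^2$ on $|\zeta|=r$ is
$$(1-r^2)\sum_{n\ge0}r^{4n}\|T^nf\|^2.$$
It is at most $\|f\|^2$, and it tends to $0$. The assertions on $\e_r$ follow from \eqref{energy} and \eqref{FG}.

Now let $g\ne0$ be supported in a Borel set $E$. Since $\|x^g-g\|\le\|x^g\|$, we have $2{\rm Re}(x^g|g)\ge\|g\|^2$, and so $\|\one_Ex^g\|\ge\|g\|/2$. Moreover $[x^g]_\zeta\ge[\one_Ex^g]_\zeta$. If $\Theta$ vanished on $E$, we would get $\e_r(g)\ge\|g\|/2$, which is impossible. If $E$ is an atom carrying the scalar function $\vartheta$, then the mean value of $1-|\zeta\vartheta(\zeta^2)|^2$ on $|\zeta|=r$ tends to $0$, so $\vartheta$ is inner.
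\end{proof}

\subsection{The local character of the range}
We prove Theorem \ref{local}. The argument is a trace class comparison in the spirit of the Kato--Rosenblum theorem, which was brought to this subject in \cite{GPT,GP3}.

Assume that $D$ agrees with $D'\in\Xi$ on an open interval $O$, relatively compact in $(0,\infty)$. Primes will refer to $D'$. The function $\ell=\Delta'/\Delta$ is holomorphic on $O+i\R$ and positive on $O$. By the Stieltjes inversion formula, $\rho'=\ell^{-1}\rho$ and $\tilde\rho'=\ell\tilde\rho$ on $O$. Fix a real function $\phi\in C_c^\infty(O)$, and define $Y=Y_1\oplus Y_2:\cE\to\cE'$ by
$$Y_1f=\phi\,\ell^{1/2}f,\qquad Y_2f=\phi\,\ell^{-1/2}f .$$
Since the angles coincide on $O$,
\begin{equation}\label{Y}
Y\Theta=\Theta'Y,\qquad [Yx]'_\zeta=[\phi x]_\zeta .
\end{equation}

\begin{lemma}\label{commutator}
There exist a finite measure $\varpi$ and vectors $a_\omega\in\cE$, $b_\omega\in\cE'$ such that
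$$Y\bQ-\bQ'Y=\int(\,\cdot\,|a_\omega)\,b_\omega\,d\varpi,\qquad
\int\|(1+\sigma)^{1/2}a_\omega\|\,\|b_\omega\|\,d|\varpi|<\infty .$$
\end{lemma}

\begin{proof}
For $f\in C_c^\infty(O)$, choose $\tilde f$ supported in $O+i\R$. Then $\ell\tilde f$ is an almost analytic extension of $\ell f$. The first formula in \eqref{Cformula} therefore gives $C'(\ell f)=Cf$, as functions on $\R$. Put $\psi=\phi\ell^{-1/2}$. For $f\in C_c^\infty(0,\infty)$, the second formula in \eqref{Cformula} now gives
$$(Y_2C-C'Y_1)f(\tau)=\big(\psi Cf-C(\psi f)\big)(\tau)=\int\frac{\psi(\tau)-\psi(\sigma)}{\sigma-\tau}f(\sigma)\,d\rho(\sigma).$$
The kernel is
$$\frac{\psi(\tau)-\psi(\sigma)}{\sigma-\tau}=\int\frac{d\pi_\psi(\omega)}{(\sigma-\omega)(\tau-\omega)} .$$
Hence the block $Y_2Q-Q'Y_1$ has the required form, with the measure $\pi_\psi$ and
$$a_\omega=\frac{\sigma^{-1/2}}{\sigma-\overline\omega},\qquad b_\omega=\frac{\tau^{1/2}}{\tau-\omega}.$$
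Here we use $\int(1+\sigma^{-1})\,d\rho<\infty$. The other block, $Y_1C^*-C'^*Y_2$, is the adjoint of $-(Y_2^*C'-CY_1^*)$. Now $Y^*$ is the operator $Y$ with the roles of $D$ and $D'$ exchanged. So the same computation applies, with $\psi=\phi\ell^{1/2}$, and gives the vectors $a_\omega=(\tau-\omega)^{-1}$ and $b_\omega=(\sigma-\overline\omega)^{-1}$. We take the disjoint union of the two families.
\end{proof}

Realize $D$ by a triple. Let $g=(1,0)$, $x=x^g$ and $y=\Theta x$, so that $F=\Phi(\zeta^2)$. By \eqref{system} and \eqref{FG}, for $a\in\cE$,
$$(y|a)=(F|J\iota\overline{a_1})+\zeta(TF|\tilde\iota a_2).$$
By \eqref{smooth}, this function of $\zeta$ belongs to $L^2_+$, with norm at most $M'\|(1+\sigma)^{1/2}a\|$, where $M'$ depends only on $\|u\|$. On the other hand, by \eqref{Y},
$$(I-\zeta\bQ'\Theta')Yx=Yg+\zeta(Y\bQ-\bQ'Y)y .$$
Lemma \ref{commutator} then gives
$$Yx=x'^{\,Yg}+\zeta\int(y|a_\omega)\,x'^{\,b_\omega}\,d\varpi .$$
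We take the norm $[\,\cdot\,]'_\zeta$, average over $|\zeta|=r$, and apply the Cauchy--Schwarz inequality. The mean value of $[\phi x]_\zeta$ is at most
$$\e'_r(Yg)+M'\int\|(1+\sigma)^{1/2}a_\omega\|\,\e_r'(b_\omega)\,d|\varpi| .$$
This tends to $0$ as $r\to1$, by Proposition \ref{necessary} and dominated convergence.

By \eqref{localenergy}, the functions $z\mapsto(1-r^2)^{1/2}\|\phi(A)\Phi(rz)\|$ tend to $0$ in $L^1(\T)$. Their squares are uniformly integrable by Lemma \ref{density}, so they tend to $0$ in $L^2(\T)$. In other words,
\begin{equation}\label{abel}
(1-r^2)\sum_{n\ge0}r^{2n}\|\phi(A)T^nu\|^2\longrightarrow0 .
\end{equation}
Under the assumption of Theorem \ref{local}, a partition of unity extends \eqref{abel} to every $\phi\in C_c^\infty(0,\infty)$. Lemma \ref{ends} then shows that $D\in\Xi$. The converse is trivial, and Theorem \ref{local} is proved.

\subsection{Discrete actions}
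We prove Corollary \ref{discrete}. Suppose first that $\xi=\one_{(b,a)}$ with $0<b<a$. Then $\rho$ and $\tilde\rho$ are point masses of size $a-b$, located at $a$ and at $b$. We have $C=1$ and $Q=\sqrt{b/a}$, so
$$U(D)=\frac{a-b}{\sqrt a}\,\frac{\alpha}{1-\sqrt{b/a}\;z\alpha\delta}.$$
If $\alpha$ and $\delta$ are inner, the functions $\alpha(z\alpha\delta)^n$ are orthonormal. Hence $\|U(D)\|^2=a-b$ and $D\in\Xi$.

In the general case, $\m$ is purely atomic, and its set of atoms is $\Sigma$. Near each point of $(0,\infty)$, a datum with inner angles agrees with one of the preceding data. It therefore belongs to $\Xi$ by Theorem \ref{local}. Together with Proposition \ref{necessary}, this proves bijectivity.

The inverse map is weakly continuous by \eqref{continuity}, and so it is continuous, since the norm is constant. Conversely, let $u_n\to u$, all with action $\xi$. By Montel's theorem, every subsequence of the angles has a cluster point $\Theta$, and $U(\xi,\Theta)=u$ by \eqref{continuity}. Thus $(\xi,\Theta)\in\Xi$, and $\Theta$ is the angle of $u$. Finally, $\gamma\mapsto U(\gamma D)$ is continuous on the compact group $\Gamma$, so $u(t)=U(\gamma_tD)$ is almost periodic.

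\section{Invariant tori}\label{sectori}

\subsection{Recurrent solutions are reflectionless}
We begin the proof of Theorem \ref{tori} with the implication (b)$\Rightarrow$(c). We work in the Hankel triple of $u_0$. If $f$ belongs to the continuous subspace of $A$, Wiener's theorem shows that $\{t:|(e^{itA}f|g)|>\e\}$ has density zero. The same holds for $B$. By (b) and a diagonal argument, we can choose times $t_n$ such that $u_n:=u(t_n)\to u_0$, while $e^{it_nA}$ and $e^{it_nB}$ tend weakly to $0$ on the respective continuous subspaces.

Polynomials form a common core, on which $H_{u_n}\to H_{u_0}$ and $K_{u_n}\to K_{u_0}$. So these operators converge in the strong resolvent sense. In particular, $J_n=\sgn H_{u_n}$ converges strongly to $J$ on $\cR_{u_0}$, and $\tilde J_n=\sgn K_{u_n}$ converges strongly to $\tilde J$ on $(\ker K_{u_0})^\perp$. With $V_n=V_{t_n}$ as in \eqref{Vt}, consider the closed subspace
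$$\cG=\{f\in\cR_{u_0}:\ V_nf\to f\}.$$
For bounded continuous $\phi$, we have $V_n\phi(A)u_0=\phi(H_{u_n}^2)u_n\to\phi(A)u_0$. Hence $\cH_0\subset\cG$, and $P_1\cG\subset\cG$.

Let $f\in\cG$ belong to the continuous subspace of $A$. Then
$$V_ne^{it_nA}Jf=J_nV_nf\to Jf .$$
For $g\in\cG$, it follows that $(Jf|g)=\lim(e^{it_nA}Jf|g)=0$. Therefore $Jf\in\cH_1$, and $e^{it_nA}Jf=e^{it_nB}Jf$. Since $\tilde J$ is antilinear, $e^{it_nB}\tilde Je^{it_nB}=\tilde J$, and we obtain
$$V_n\tilde JJf=\tilde J_nV_ne^{it_nA}Jf\to\tilde JJf .$$
So $Nf=P_1\tilde JJf$ belongs to $\cG$. It also belongs to the continuous subspace of $A$, because $A=B$ on $\cH_1$. By induction, $JN^jf\in\cH_1$ for every $j\ge0$.

Now solve \eqref{system} with $x_2=0$ and with $x_1$ vanishing at the atoms. Then $F=\sum_j\zeta^{2j}N^j\iota x_1$. So $JF\in\cH_1$, that is, $y_1=0$. Hence $\alpha_\sigma$ vanishes on the continuous part of $\rho$.

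The same argument applies with $(A,J)$ and $(B,\tilde J)$ exchanged. With $\tilde N=P_1JP_1\tilde J$, it shows that $\tilde J\tilde N^jf\in\cH_1$ whenever $f\in\cG$ belongs to the continuous subspace of $B$. If $x_1=0$ and $x_2$ vanishes at the atoms, then $G=\sum_j\overline\zeta{}^{2j}\tilde N^j\tilde\iota\,\overline{x_2}$, so $y_2=0$. Hence $\delta_\sigma$ vanishes on the continuous part of $\tilde\rho$, and (c) holds.

\subsection{Almost periodic solutions}
If (c) holds, then $u(t)=U(\gamma_tD)$ by \eqref{linear}. The map $\gamma\mapsto U(\gamma D)$ is weakly continuous on $\Gamma$ by \eqref{continuity}, and this gives (a). Moreover, the angle vanishes on the singular continuous part of $\m$, so this part is zero by Proposition \ref{necessary}.

If (a) holds, any finite family of Fourier coefficients returns within a given distance of its initial value on a set of times of positive upper density. Since $\|u(t)\|=\|u_0\|$, this gives (b).

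Assume that the solution is almost periodic with values in $L^2_+$. Then (a) holds and the trajectory is relatively compact. Each $U(\gamma D)$, $\gamma\in\Gamma$, is a weak limit of points of the trajectory, hence a strong limit. It has the norm of $u_0$, so $\gamma D\in\Xi$. Conversely, suppose that $D$ is reflectionless and $\Gamma D\subset\Xi$. Then the weakly continuous map $\gamma\mapsto U(\gamma D)$ has constant norm, so it is continuous, and the solution is almost periodic. Theorem \ref{tori} is proved.

\subsection{Invariant measures}
We prove Corollary \ref{measures}. Let $\mathbb P$ be an ergodic invariant probability measure. Apply Birkhoff's theorem to the indicator functions of a countable basis of open sets, and to the functions $u\mapsto e^{i{\rm Re}(u|f)}$ with $f$ in a countable dense set. We obtain a point $u_0$ of the support of $\mathbb P$ for which all these time averages converge to the corresponding integrals. This point satisfies (b), so $D=\chi(u_0)$ is reflectionless. Since $\gamma_t$ is equidistributed in $\Gamma$,
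$$\int e^{i{\rm Re}(u|f)}\,d\mathbb P(u)=\int_\Gamma e^{i{\rm Re}(U(\gamma D)|f)}\,d\gamma$$
for $f$ in the dense set, hence for every $f$. A probability measure on $L^2_+$ is determined by its Fourier transform, and the corollary follows.

\section{Two examples}\label{secex}

In this section we prove Theorem \ref{examples}. All the actions will have compact support in $(0,\infty)$. Hence $c_0=0$, the operator $C$ is unitary, and the Hankel operators obtained are bounded. By \eqref{Cformula}, $Q-C$ has a bounded kernel, so it is compact.

\subsection{Pure point spectrum without compactness}
We take spectral data in geometric progression. Such data, accumulating at $0$, were related to Toeplitz operators in \cite{GG5}. Here they accumulate at $1$. Let $\xi$ be the indicator function of $\bigcup_{j\ge0}(1+q^{2j+2},1+q^{2j+1})$. Then
$$\Delta(1+\omega)=\prod_{j\ge0}\frac{q^{2j+1}-\omega}{q^{2j+2}-\omega}.$$
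As $\e\to0^+$, $\Delta(1-\e)$ is comparable to $\e^{-1/2}$, so there is no atom at $1$. Computing residues, we find that $\rho$ and $\tilde\rho$ consist of the masses
\begin{align*}
\rho_j&=(1-q)q^{3j+1}\prod_{k=1}^j\frac{1-q^{2k-1}}{1-q^{2k}}\prod_{k\ge1}\frac{1-q^{2k+1}}{1-q^{2k}}&&\text{at }1+q^{2j+1},\\
\tilde\rho_j&=(1-q)q^{j+1}\prod_{k=1}^j\frac{1-q^{2k+1}}{1-q^{2k}}\prod_{k\ge1}\frac{1-q^{2k-1}}{1-q^{2k}}&&\text{at }1+q^{2j+2}.
\end{align*}
Constant unimodular angles $(\alpha_j),(\delta_j)$ are realized with $\cH=L^2(\rho)$ and $\cH_1=0$, and then
$$T=C^*\,{\rm diag}(\delta_j)\,Q\,{\rm diag}(\alpha_j).$$

Let $D_+$ be the datum with $\alpha_j=\delta_j=1$. Then $T-I$ is compact, so $I-zT$ is invertible for all but countably many $z\in\T$. In Lemma \ref{density} we thus have $d=0$. Hence $D_+\in\Xi$, as also follows from \cite{GP1}. We set $u_0=U(D_+)$. By Lemma \ref{embedding}, it has the announced spectral properties.

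Let $D_-$ be the datum with $\alpha_j=\delta_j=(-1)^j$. We claim that $D_-\notin\Xi$. Call a matrix negligible if its entries are $O(r^{m+j})$ for some $r<1$. By \eqref{Cformula}, the matrix of $C$ in the normalized bases is
$$C_{mj}=\frac{\sqrt{\tilde\rho_m\rho_j}}{q^{2j+1}-q^{2m+2}}=\eta_{m-j}\big(1+O(q^{2\min(m,j)})\big),\qquad \eta_n=\frac{c\,q^{n/2}}{1-q^{2n+1}},$$
with $c>0$. Identify $\ell^2$ with $L^2_+$. Up to negligible matrices, both $C$ and $Q$ equal the Toeplitz operator with the real analytic symbol $\eta(z)=\sum_{n\in\Z}\eta_nz^n$. Modulo negligible matrices, such operators multiply like their symbols. Since $C$ is unitary, $|\eta|=1$ on $\T$. For $D_-$, we conclude that $T$ differs by a negligible matrix from the Toeplitz operator with symbol
$$\psi(z)=\eta(-z)/\eta(z).$$

The function $\psi$ is not constant, because $\eta_0\eta_1\ne0$, and it satisfies $\psi(z)\psi(-z)=1$. So there is an arc on which the derivative of $\arg\psi$ is at least some $2a>0$. Let $f\neq0$ be smooth and supported in this arc. Integration by parts shows that, for $k\le an$, the $k$-th Fourier coefficient of $\psi^nf$ is $O((n+|k|)^{-M})$ for every $M$. Therefore $f_n=\Pi(\psi^nf)$ satisfies
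$$\|f_n\|\to\|f\|,\qquad \sum_n\|Tf_n-f_{n+1}\|<\infty .$$
For $m$ large, $T^nf_m$ does not tend to $0$. If $D_-$ belonged to $\Xi$, the space $\mathcal M$ of Lemma \ref{embedding} would contain $\cH_0=\cH$, and $T^n$ would tend to $0$ strongly. This proves the claim.

Since $q$ is transcendental, the numbers $1+q^n$, $n\ge1$, are rationally independent. By Kronecker's theorem, $\Gamma=\T^\Sigma$, so $D_-\in\Gamma D_+$. Along some sequence of times, $u(t)$ therefore converges weakly to $U(D_-)$, whose norm is smaller than $\|u_0\|$. This proves (i).

\subsection{An invariant torus with absolutely continuous spectrum}
We start from reflectionless data on an interval, and add atoms at widely separated scales near its ends. Each scale suppresses the loss of mass on one half of the circle. The idea resembles the sparse barriers of Simon and Spencer \cite{SS}.

Let $E=(2,3)$. Consider a finite or infinite sequence with $r_1=1$ and $0<r_{j+1}\le r_j/2$. Put $\xi=1/2$ on $E$. Outside $E$, put $\xi(\sigma)=1$ if the number of $j$ with $r_j>{\rm dist}(\sigma,E)$ is odd, and $\xi(\sigma)=0$ otherwise. At an endpoint $\sigma_0$ of $E$, formula \eqref{Delta} gives
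$$\big|\log|\Delta(\sigma_0+i\e)|\big|\le\tfrac12\log\tfrac1\e+O(1).$$
Consequently, uniformly with respect to the sequence,
\begin{equation}\label{tight}
\m([\sigma_0-\e,\sigma_0+\e])=O(\sqrt\e).
\end{equation}
Thus $\m$ consists of an absolutely continuous part on $E$ and of atoms at the points $2-r_j$ and $3+r_j$. We take $\alpha_\sigma=\delta_\sigma=0$ and $\beta_\sigma=1$ on $E$. At the atoms we take arbitrary unimodular constants, which we call phases. Let $d$ be the function of Lemma \ref{density} for a triple realizing this datum, and set
$$\varphi_n(z)=\max(0,(-1)^{n+1}{\rm Re}\,z),\qquad z\in\T.$$

\begin{lemma}\label{half}
If the sequence has finite length $n$, then $\int_\T\varphi_nd=0$ for all phases.
\end{lemma}

\begin{proof}
On $E$ we have $\Delta(\sigma+i0)=i/w(\sigma)$ with $w>0$. The densities of $\rho$ and $\tilde\rho$ are $w/\pi$ and $1/(\pi w)$. We use their square roots to identify both absolutely continuous subspaces with $L^2(E)$. The real part of $1/\Delta(\sigma+i0)$ vanishes on $E$. So, by \eqref{Cformula}, the compression $C_E$ of $C$ has the principal value kernel
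$$\frac1\pi\sqrt{\frac{w(\sigma)}{w(\tau)}}\,\frac1{\sigma-\tau}.$$
For the action $\frac12\one_E$, we have $w=w_0:=((\sigma-2)/(3-\sigma))^{1/2}$, and this kernel defines a unitary operator $C_0$. The kernel of $C_0+C_0^*$ is
$$\frac1{\pi\sqrt{w_0(\sigma)w_0(\tau)}}\;\frac{w_0(\sigma)-w_0(\tau)}{\sigma-\tau}.$$
It is nonnegative definite by Loewner's theorem, since $w_0$ extends to a Herglotz function. So the spectrum of $C_0$ lies in $\{z\in\T:{\rm Re}\,z\ge0\}$.

For a sequence of length $n$, $\xi$ coincides near $\overline E$ with $\frac12\one_E$ if $n$ is even, and with $1-\frac12\one_E$ if $n$ is odd. Up to a factor which is smooth and positive on $\overline E$, the function $w$ is then $w_0$ or $1/w_0$ respectively. Both functions are integrable, so this factor changes the kernel only by a Hilbert--Schmidt one. Modulo compact operators, we thus have $C_E=C_0$ for $n$ even and $C_E=-C_0^*$ for $n$ odd, and
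$$I-\zeta\bQ\Theta(\zeta)=I-\zeta^2(C_E^*\oplus C_E).$$
The left hand side is a polynomial in $\zeta$. It is Fredholm on the connected open set where $\zeta^2\notin\{z\in\T:(-1)^n{\rm Re}\,z\ge0\}$, and it is invertible at $0$. By the analytic Fredholm theorem, it is invertible on this open set outside a discrete subset. So $x=x^{(1,0)}$ is bounded near almost every $\zeta\in\T$ with $\varphi_n(\zeta^2)>0$. Since $\|\Theta(\zeta)x\|\ge|\zeta|\|x\|$, identity \eqref{energy} gives
$$(1-|\zeta|^2)\|\Phi(\zeta^2)\|^2\le(1-|\zeta|^4)\|x\|^2 .$$
Hence $d=0$ almost everywhere on $\{\varphi_n>0\}$.
\end{proof}

\begin{lemma}\label{semicontinuity}
Given $r_1,\dots,r_n$, there exists $s_n>0$ such that $\int_\T\varphi_nd\le1/n$ for every infinite sequence which extends them with $r_{n+1}\le s_n$, and for all phases.
\end{lemma}

\begin{proof}
Otherwise there are data $D_k$ of this kind with $r_{n+1}\to0$ and $\int\varphi_nd_k>1/n$. We may assume that the phases converge at the $2n$ common atoms. Let $D$ be the datum of length $n$ with the limiting phases. Then $\Delta_k/\Delta\to1$ locally uniformly on $\C\setminus\{2,3\}$. So the densities on $E$ and the masses of the common atoms converge.

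Normalizing by the square roots of the densities and masses, we identify every $\cE_k$ with the fixed space $(L^2(E)\oplus\ell^2)^2$, and $\cE$ with a subspace of it. By \eqref{tight}, the vectors which represent a given continuous function of $\sigma$ converge in norm. The operators $C_k$ and $C$ are unitary, so \eqref{CQ} also gives their adjoints. It follows that $\bQ_k\to\bQ$ strongly on $\cE$. Clearly $\Theta_k(\zeta)\to\Theta(\zeta)$ on $\cE$ as well. By the Neumann series, $x_k^{(1,0)}(\zeta)\to x^{(1,0)}(\zeta)$ for every $\zeta\in\D$.

Therefore $v_k\rightharpoonup v$. The functions $(\Phi_k(\zeta^2)|u_k)=\int x_{k,1}\,d\rho_k$ also converge pointwise. By Lemma \ref{density}, $|v_k|^2+d_k\to|v|^2+d$ weakly as measures. Since $\liminf\int\varphi_n|v_k|^2\ge\int\varphi_n|v|^2$, we get
$$\limsup_k\int\varphi_nd_k\le\int\varphi_nd .$$
The right hand side is zero by Lemma \ref{half}, a contradiction.
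\end{proof}

Finally, define an infinite sequence by $r_{n+1}=\min(s_n,r_n/2)$. For all phases, $\int\varphi_nd\le1/n$ for every $n$. As $\varphi_n$ depends only on the parity of $n$, we get $d=0$ almost everywhere. So the whole torus of these reflectionless data is contained in $\Xi$. By Theorem \ref{tori}, the corresponding solutions are almost periodic with values in $L^2_+$. The spectral type of $H_u^2$ on $\cR_u$ lies between $\rho$ and $\m$, as noted in Subsection \ref{evolution}, so its absolutely continuous spectrum is $[2,3]$. This proves (ii).

\end{document}
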